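\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumitem,microtype}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kos}{\operatorname{Kos}}

\title[The resolution property and finite covers]{The resolution property for schemes\\ with quasi-projective normalization}
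\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when the standard $t$-structure of a scheme is generated by vector bundles. Our main theorem says that a scheme of finite type over a field has the resolution property if it admits a finite surjection from a quasi-projective scheme. This answers Totaro's question, in every dimension and characteristic, for schemes of finite type over a field in which each finite set of points lies in an affine open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{What is known}

Many arguments in derived categories of schemes begin by resolving a sheaf by simpler objects. Perfect complexes are always available for this purpose, as Thomason and Trobaugh discovered \cite{TT90}. Hrbek, Lank and Pizzirani proved a version which keeps track of cohomological degree. For a quasi-compact quasi-separated scheme $X$, and for many algebraic stacks, the aisle $D^{\leq 0}_{\mathrm{qc}}(X)$ is generated by perfect complexes \cite{HLP25}. They used this to classify the compactly generated tensor $t$-structures.

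The strongest form of such a statement is that the generators can be taken to be vector bundles. For a separated Noetherian scheme this is the \textit{resolution property}: every coherent sheaf is a quotient of a locally free sheaf of finite rank. Totaro asked whether it always holds \cite[Question 1]{Tot04}.

The answer is positive when there is an ample family of line bundles, which covers quasi-projective schemes and separated regular schemes \cite[\S 2.1]{TT90}. Without line bundles the problem is much harder. Schr\"oer and Vezzosi settled normal surfaces \cite{SV04}, and Gross settled all separated surfaces \cite{Gro12}. In higher dimension, Mathur and Schr\"oer obtained the resolution property away from codimension three for reduced separated excellent schemes \cite{MS23}. Perling and Schr\"oer constructed nontrivial vector bundles on certain proper schemes \cite{PS17}.

A basic source of schemes with few line bundles is the gluing of projective schemes along finite maps \cite{Fer03}. For instance, embed $\PP^m\times\PP^m$ in two projective spaces, by $\cO(1,2)$ and by $\cO(2,1)$, and glue the two spaces along it. The result is proper and has trivial Picard group.

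\subsection{What we do}

\subsubsection{Resolution}

We prove that all schemes of this kind have enough vector bundles.

\begin{theorem}\label{thm:main}
Let $X$ be a scheme of finite type over a field. If there is a finite surjective morphism $Y\to X$ with $Y$ quasi-projective, then $X$ has the resolution property.
\end{theorem}

The cover need not be flat, and $X$ need not be reduced. Combining the theorem with a projectivity criterion of Benoist \cite{Ben13} gives an intrinsic statement.

\begin{corollary}\label{cor:AF}
Let $X$ be a scheme of finite type over a field in which every finite set of points lies in an affine open subset. Then $X$ has the resolution property.
\end{corollary}

To our knowledge, these results are new already for proper threefolds. They do not settle Totaro's question for all separated schemes. In particular, a normal scheme which satisfies either hypothesis is itself quasi-projective.

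The proof starts with a long perfect complex and shortens it one degree at a time. We cancel the top term of a complex $P$ against the dual of a second complex of the same length. This creates an unwanted term at the bottom, which must be absorbed by $P$ itself. Absorption is possible if $P$ has many very positive sections, while its terms in positive degrees have small rank and are not very negative. Proposition~\ref{prop:step} shows that these properties survive the cancellation.

To begin the induction, we use complexes on $X\times\PP^d$ supported on the graph of $Y$. They can be twisted by $\cO(1)$ even if $X$ has no nontrivial line bundles. The key construction is Proposition~\ref{prop:kernel}, which produces such complexes with almost all of their rank in two adjacent degrees. It rests on the pure resolutions of Eisenbud and Schreyer \cite{ES09}.

Two other ideas have precedents. De Jong's proof of Gabber's theorem removes singularities of sheaves by taking kernels of maps between large direct sums \cite{dJ}. Our use of power maps of $\PP^d$ parallels Arapura's use of Frobenius together with linear resolutions \cite{Ara04}.

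\subsubsection{Generation}

For these schemes, the generation theorem of \cite{HLP25} now takes its sharpest form.

\begin{corollary}\label{cor:gen}
Let $X$ be as in Theorem~\ref{thm:main} or Corollary~\ref{cor:AF}.
\begin{enumerate}
\item The aisle $D^{\leq 0}_{\mathrm{qc}}(X)$ is generated by vector bundles.
\item Every perfect complex on $X$ is quasi-isomorphic to a bounded complex of vector bundles.
\item $X$ is the quotient of a quasi-affine scheme by a free action of some $\mathrm{GL}_r$.
\item Every algebraic stack which admits a finite locally free surjection from $X$ has the resolution property.
\end{enumerate}
\end{corollary}

\section{Preliminaries}

\subsection{Complexes}

Tensor products, duals and pullbacks of complexes are derived. An object $P$ is an \textbf{iterated extension} of $Q_1,\dots,Q_h$ if there are morphisms $0=P_0\to\cdots\to P_h=P$ whose cones are $Q_1,\dots,Q_h$. Direct summands of iterated extensions of objects from a given class are closed under extensions. We also use two elementary facts.

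\begin{enumerate}[label=(C\arabic*)]
\item\label{C:horse} Consider a triangle $P'\to P\to P''\to P'[1]$ and morphisms $F'\to P'$ and $F''\to P''$. If the second lifts to $P$, then the cone of the resulting map $F'\oplus F''\to P$ is an extension of the two cones. This follows from the octahedral axiom.
\item\label{C:ghost} Suppose a complex has cohomology in at most $\ell$ consecutive degrees. If a section $u$ of a line bundle kills its cohomology sheaves, then $u^\ell$ acts as zero on the complex.
\end{enumerate}

\subsection{Results from the literature}

\subsubsection{Blowups}\label{ss:RG}
Let $S$ be a Noetherian scheme, $U\subseteq S$ an open subset, and $f\colon Z\to S$ a proper morphism. A blowup of $S$ is \textbf{$U$-admissible} if its center misses $U$. If $f$ is an isomorphism over $U$, then some $U$-admissible blowup of $S$ factors through $f$. If $f$ is finite over $U$, then the strict transform of $Z$ is finite over some $U$-admissible blowup of $S$. See \cite[I, 5.7.12 and 5.7.10]{RG71}.

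\subsubsection{Numbers of generators}\label{ss:Forster}
Let $R$ be a Noetherian ring of dimension at most $n$. A finite $R$-module whose fibers at closed points have dimension at most $\rho$ is generated by $\rho+n$ elements \cite{For64}.

We apply this to a perfect complex $P$ of Tor-amplitude in $[a,b]$, resolving from the top down. Suppose $j_0>a$, $\rho\geq1$, and $\dim H^j(P\otimes k(x))\leq\rho$ for all $j\geq j_0$ and all closed points $x$. Then $P$ is represented by finite projective modules in degrees $[a,b]$ which are free of rank at most $C\rho$ in degrees $\geq j_0$. Here $C$ depends only on $n$ and $b-a$.

\subsubsection{Fujita vanishing}\label{ss:Fujita}
Let $L$ be an ample line bundle and $F$ a coherent sheaf on a projective scheme over a field. There is an $m_0$ such that $H^b(F\otimes L^m\otimes L')=0$ for all $b>0$, all $m\geq m_0$, and all nef line bundles $L'$ \cite{Fuj83}.

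\subsubsection{Pure resolutions}\label{ss:pure}
Let $k$ be a field and let $d_0<\cdots<d_r$ be integers. Some nonzero graded module of finite length over $k[z_1,\dots,z_r]$ has a minimal free resolution $\FF$ with $\FF_i$ generated in degree $d_i$ \cite[Theorem 0.1]{ES09}. The ranks $\beta_i$ of the $\FF_i$ are proportional to $\prod_{j\neq i}|d_j-d_i|^{-1}$ \cite{HK84}. For the degree sequence $(0,1,b,2b,\dots,(r-1)b)$, it follows that
\begin{equation}\label{eq:pure}
(\beta_2+\cdots+\beta_r)/\beta_1\longrightarrow 0\qquad\text{as } b\to\infty .
\end{equation}

\subsubsection{Aisles}\label{ss:aisle}
Let $R$ be a Noetherian ring, and let $Q\in D^{\leq0}(R)$ be a perfect complex with $\operatorname{supp}H^0(Q)=\operatorname{Spec}R$. Then $R$ is a direct summand of an iterated extension of complexes $Q[j]$ with $j\geq0$. Indeed, $Q$ and $R$ have the same Thomason filtration, so they generate the same aisle by \cite{AJS10}; see also \cite[Theorem 1.3]{HLP25}. The compact objects of this aisle are the summands just described \cite[Theorem 4.5]{SP16}.

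\subsection{Charts}

\begin{convention}\label{conv}
Until the proof of Theorem~\ref{thm:main}, $X$ is a proper scheme of dimension $n$ over an algebraically closed field $k$, and $Y\to X$ is a finite surjection with $Y$ projective. We fix a finite cover of $X$ by nonempty affine opens $U_i$, called \textbf{charts}. The index $i$ is dropped when only one chart is in use.
\end{convention}

The next lemma is a version of a theorem of Goodman \cite{Goo69}.

\begin{lemma}\label{lem:chart}
There is a blowup $\pi_i\colon X_i\to X$, in an ideal $\fa_i$ with zero set $X\setminus U_i$, such that $X_i\setminus U_i$ is the support of an ample effective Cartier divisor $D_i$.
\end{lemma}

\begin{proof}
Let $Z_0$ be a projective closure of the affine scheme $U_i$. Its boundary supports an ample effective Cartier divisor, and this property is preserved by $U_i$-admissible blowups. Apply \S\ref{ss:RG} to the closure of $U_i$ in $Z_0\times X$. We get an admissible blowup $Z_1\to Z_0$ and a morphism $Z_1\to X$ which is an isomorphism over $U_i$. By \S\ref{ss:RG} again, some admissible blowup $X_i=\operatorname{Bl}_{\fa_i}X$ factors through $Z_1$. We may assume that $\fa_i$ has zero set $X\setminus U_i$. The universal properties show that $X_i$ is also the blowup of $Z_1$ in $\fa_i\cO_{Z_1}$.
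\end{proof}

Let $E_i$ be the exceptional divisor, and let $s_i$ be the canonical section of $\cO(D_i)$. For a Cartier divisor $Z$ on $X_i$, put $\cA_i(Z)=\mathbf{R}\pi_{i*}\cO(Z)$. Replacing $\fa_i$ by a power and $D_i$ by a multiple, we arrange that
\[
\cA_i(-mE_i)=\fa_i^m\quad(m\geq1),\qquad E_i\leq D_i .
\]
Note that $D_i$ is at most a multiple of $E_i$.

We use the same letter for a perfect complex on $X$ and for its pullback to $X_i$. For two such complexes,
\[
\Hom_{X_i}(P,P'(Z))=\Hom_X(P,P'\otimes\cA_i(Z)).
\]
If $Z\leq -E_i$, we may compose with $\cA_i(Z)\to\fa_i\to\cO_X$. Thus a morphism $P\to P'(Z)$ on $X_i$ \textbf{descends} to a morphism $P\to P'$ on $X$, whose pullback is the composite $P\to P'(Z)\to P'$. Descent commutes with duality.

The following lemma controls the interaction between different charts.

\begin{lemma}\label{lem:orth}
There is an integer $m_0\geq1$ with the following property. Let $P,P'$ be perfect on $X$. Suppose $\varphi\colon P\to P'$ is descended from the composite of morphisms
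\[
P\to\cO^r[-a](Z_1),\qquad \cO^r[-a]\to P'(Z_2)
\]
on $X_i$, where $Z_1+Z_2\leq-E_i$. Let $j$ be any index and let $m,m'\geq m_0$.
\begin{enumerate}
\item If $Z_1=mD_i$ and $b>a$, then $\varphi\alpha=0$ for every $\alpha\colon\cO^t[-b]\to P(m'D_j)$ on $X_j$.
\item If $Z_2=mD_i$ and $b<a$, then $\gamma\varphi=0$ for every $\gamma\colon P'\to\cO^t[-b](Z)$ on $X_j$, provided that either $Z=m'D_j$, or $Z=-m'E_j$ and $m\geq m_0m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $X$, the morphism $\varphi$ factors through $\cA_i(Z_1)^r[-a]$, and $\varphi^\vee$ factors through $\cA_i(Z_2)^r[a]$. So it suffices to show that $\cA_i(mD_i)\otimes\cA_j(Z)$ has no hypercohomology in positive degrees, for $Z$ as in (2). By the K\"unneth and projection formulas, this hypercohomology is that of
\[
C\otimes\big(\cO(mD_i)\boxtimes\cO(Z)\big),\qquad C=\mathbf{L}(\pi_i\times\pi_j)^*\Delta_*\cO_X ,
\]
on $X_i\times_k X_j$. The complex $C$ has coherent cohomology in degrees $\leq0$, supported on $X_i\times_XX_j$. Only finitely many of its cohomology sheaves can contribute. On $X_i\times_XX_j$ the classes $D_i$ and $D_j$ are nef, and $D_i+D_j$ is ample. So is $eD_i-E_j$ for $e\gg0$, because $-E_j$ is $\pi_j$-ample. Now apply \S\ref{ss:Fujita}.
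\end{proof}

\section{Families}

We will work with complexes which depend on two positive integers $\nu$ and $N$.

\begin{convention}
A statement holds \textbf{eventually} if it holds whenever $\nu\geq\nu_0$ and $N\geq N_0(\nu)$, for some integer $\nu_0$ and some function $N_0$. A \textbf{family} of integers, complexes or morphisms is indexed by the pairs $(\nu,N)$. It need only be defined eventually, and two families which eventually agree are identified. A family is \textbf{stationary} if it does not depend on $N$, and \textbf{constant} if it depends on neither index.

We write $a=O(b)$ if $|a|\leq Cb$ eventually, for a constant $C$. Note that every stationary integer is eventually at most $N$. Ranks of free modules and multiplicities in direct sums are always stationary. Finally, we put
\[
M=\nu N ,
\]
and a \textbf{scale} $\sigma$ is either $N$ or $M$.
\end{convention}

Fix a chart. Families of perfect complexes on $X_i$ form a triangulated category. Those which are killed by $s^m$ for some $m=O(\sigma)$ form a thick subcategory. Let $\cQ_i(\sigma)$ be the Verdier quotient. Duality acts on it, and there is an exact functor $\cQ_i(N)\to\cQ_i(M)$.

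For $0\leq m=O(\sigma)$, the morphism $s^m\colon P\to P(mD)$ becomes invertible in $\cQ_i(\sigma)$. Conversely, if the cone of $P\to P''$ is killed by $s^m$, then $s^m\colon P\to P(mD)$ factors through $P''$. Hence
\[
\Hom_{\cQ_i(\sigma)}(P,P')=\operatorname*{colim}_{m=O(\sigma)}\Hom(P,P'(mD)).
\]
This has two consequences.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q:van} We have $\Hom_{\cQ_i(\sigma)}(\cO^r,\cO^t[b])=0$ for $b\neq0$, because $D$ is ample.
\item\label{Q:stat} A stationary morphism between stationary families which is defined only over $U$ determines a morphism in $\cQ_i(\sigma)$, compatibly with composition. Indeed, it extends to $X_i$ with a pole of stationary order, and any two extensions agree after a stationary increase of that order.
\end{enumerate}

\begin{definition}
Let $A$ be a constant integer and let $\rho\geq1$ be stationary. Let $\cW(A,\rho)\subseteq\cQ_i(\sigma)$ be the closure under extensions and direct summands of the objects
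\[
\cO^r[-j],\qquad j\leq A\text{ constant},\qquad r=O(\rho)\text{ if }j>0 .
\]
A family of perfect complexes on $X$ has \textbf{type $(A,\rho)$ at scale $\sigma$} if it lies in $\cW(A,\rho)$ for every chart. If $A\leq0$, then $\rho$ plays no role, and we speak of \textbf{type $A$}.
\end{definition}

Observe that $\cW(A,\rho)[1]\subseteq\cW(A-1,\rho)$. The second part of the next lemma is a weight decomposition in the sense of Bondarko \cite{Bon10}, with a bound on ranks.

\begin{lemma}\label{lem:type}
\hfill
\begin{enumerate}
\item Let $P$ be a stationary family of perfect complexes on $X$, with Tor-amplitude in a constant interval $[-\ell,A]$. Suppose that $\dim H^j(P\otimes k(x))=O(\rho)$ for $j>0$, uniformly in the closed point $x$. Then $P$ has type $(A,\rho)$ at both scales.
\item If $P\in\cW(A,\rho)$ and $A\geq1$, then there is a morphism $\eta\colon\cO^r[-A]\to P$ with $r=O(\rho)$ and $\cone(\eta)\in\cW(A-1,\rho)$.
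\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume $\ell\geq0$. By \S\ref{ss:Forster}, $P|_U$ is a summand of a complex of free modules in degrees $[-\ell,A]$, with ranks $O(\rho)$ in positive degrees. This complex extends to $X_i$ after twisting its terms by stationary multiples of $D$. Now use \ref{Q:stat}.

The claim in (2) is clear for the objects $\cO^r[-j]$. It passes to extensions by \ref{C:horse}, since \ref{Q:van} gives $\Hom(\cO^r[-A],P'[1])=0$ for $P'\in\cW(A,\rho)$. Finally, suppose $\eta$ works for $P\oplus P'\in\cW(A,\rho)$. The cone of its projection to $P$ is an extension of $\cone(\eta)$ and $P'[1]$, so it lies in $\cW(A-1,\rho)$.
\end{proof}

The morphisms $\eta$ are only defined on charts. We now turn them into a single morphism on $X$.

\begin{proposition}\label{prop:cancel}
Let $P$ have type $(A,\rho)$ at scale $\sigma$, where $A\geq1$. There is a constant $\lambda$ with the following property. Let $G$ be a family on $X$ such that $G[-A]$ has type $(A,1)$ at scale $\sigma$. Suppose that, for each $i$, there is a morphism $G\to\cO(-\lambda\sigma D_i)$ on $X_i$ which is a split epimorphism in $\cQ_i(\sigma)$. Then there are $r=O(\rho)$ and a morphism $f\colon G^r[-A]\to P$ on $X$ such that the following hold.
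\begin{enumerate}
\item Let $g\colon G^r[-A]\to P$ be a morphism on $X$ which, in each $\cQ_i(\sigma)$, kills all morphisms $\cO^t[-A]\to G^r[-A]$. Then $\cone(f+g)$ has type $(A-1,\rho)$ at scale $\sigma$.
\item We have $\gamma f=0$ for every $\gamma\colon P\to\cO^t(Z)$ on $X_j$, where $Z=-\sigma E_j$, or $Z=m'D_j$ with $m'\geq m_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\eta_i\colon\cO^{r_i}[-A]\to P(\lambda_0\sigma D_i)$ as in Lemma~\ref{lem:type}(2), with a common constant $\lambda_0\geq m_0$. Put $\lambda=\lambda_0+1$. The composite
\[
G^{r_i}[-A]\to\cO^{r_i}[-A](-\lambda\sigma D_i)\xrightarrow{\eta_i}P(-\sigma D_i)
\]
descends to a morphism $f_i$ on $X$. Set $r=\sum r_i$ and $f=(f_i)_i$. Then (2) follows from Lemma~\ref{lem:orth}(2).

For (1), work in $\cQ_i(\sigma)$. A section of $G\to\cO$ gives $w\colon\cO^{r_i}[-A]\to G^r[-A]$ with $fw=\eta_i$. As $gw=0$, the octahedral axiom shows that $\cone(f+g)$ is an extension of $\cone(\eta_i)$ and $\cone(w)[1]$. Since $\cone(w)\in\cW(A,\rho)$, both lie in $\cW(A-1,\rho)$.
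\end{proof}

\section{Kernels}

Choose an embedding $Y\subseteq\PP^d$, with $d\geq1$, such that the preimage of each $X\setminus U_i$ is cut out in $Y$, as a set, by linear forms $u_1,\dots,u_c$. The forms depend on $i$, but we may take $c$ independent of $i$. Let $\Gamma\cong Y$ be the graph in $W=X\times\PP^d$, let $I$ be its ideal, and let $p\colon W\to X$ be the projection. Every thickening of $\Gamma$ is finite over $X$, and $\cO(1)$ is ample on it.

\begin{definition}
A \textbf{kernel} is a perfect complex $\cK$ on $W$ whose cohomology is supported on $\Gamma$. We write
\[
\Phi(\cK,j)=\mathbf{R}p_*(\cK(j)),\qquad \cK^\dagger=\cK^\vee\otimes\omega_{\PP^d}[d].
\]
A \textbf{family of kernels} is required to be stationary, with Tor-amplitude in a constant interval.
\end{definition}

The complex $\Phi(\cK,j)$ is perfect on $X$. Its Tor-amplitude is contained in that of $\cK$, because $p$ is flat and $\Gamma$ is finite over $X$. By duality for $p$, we have $\Phi(\cK,0)^\vee=\Phi(\cK^\dagger,0)$.

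\begin{lemma}\label{lem:theta}
Fix a chart and a family of kernels $\cK$. Let $j$ be a family of integers.
\begin{enumerate}
\item Let $0\leq m=O(\sigma)$. In $\cQ_i(\sigma)$, the forms $u_1^m,\dots,u_c^m$ induce a split monomorphism
\[
\theta_m\colon\Phi(\cK,j)\to\Phi(\cK,j+m)^c
\]
and a split epimorphism $\Phi(\cK,j)^c\to\Phi(\cK,j+m)$.
\item For every constant $\lambda\geq1$, there is a constant $a\geq1$ such that $\theta_{aM}$ factors on $X_i$ through $\Phi(\cK,j+aM)^c(-\lambda MD)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By base change we may work on $X_i\times\PP^d$. Let $\overline\Gamma_b$ be the subscheme defined there by $I^b$. It is finite over $X_i$, so $D$ is ample on it. As $\cK^\vee\otimes\cK$ is supported on $\overline\Gamma_1$, the unit $\cO\to\cK^\vee\otimes\cK$ factors through $\cO_{\overline\Gamma_b}$ for a stationary $b$. So sections over $\overline\Gamma_b$ of a line bundle $L$ on $X_i\times\PP^d$ give morphisms $\cK\to\cK\otimes L$, compatibly with multiplication by global sections.

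For (1), it therefore suffices to find $m'=O(\sigma)$ such that $s^{m'}\in(u_1^m,\dots,u_c^m)$ in the bigraded ring
\[
R_b=\bigoplus_{\alpha,\beta\in\mathbb{Z}}H^0\big(\overline\Gamma_b,\cO(\alpha D)(\beta)\big).
\]
The $u_l$ have no common zero on the affine scheme $\overline\Gamma_1\setminus D$. Hence $s^a\in(u_1,\dots,u_c)$ in $R_1$ for a constant $a$. Increase $a$ so that $L=\cO(acD)(-1)$ is ample on $\overline\Gamma_1$. For every $e\geq1$ we obtain
\[
s^{ace}=\textstyle\sum_l v_lu_l^e,\qquad v_l\in H^0(\overline\Gamma_1,L^e).
\]
For a large stationary $e$, the $v_l$ lift to $\overline\Gamma_b$. Thus $s^{ace}=y+z$ in $R_b$, where $y\in(u_1^e,\dots,u_c^e)$ and $z^b=0$. Raising to the power $b+c\lceil m/e\rceil$ gives the required relation, with
\[
m'\leq ac^2m+ace(b+c)=O(\sigma).
\]

For (2), let $C=\cK\otimes\cO_{\lambda MD}$. Its cohomology sheaves are killed by $I^b$ and by $s^{\lambda M}$. A constant power of each $u_l$ lies locally in $I+(s)$. By \ref{C:ghost}, $u_l^{aM}$ acts as zero on $C$ for a large constant $a$. So $u_l^{aM}\colon\cK\to\cK(aM)$ factors through $\cK(aM)(-\lambda MD)$.
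\end{proof}

Kernels allow us to globalize local extensions, and to gain positivity in doing so.

\begin{lemma}\label{lem:global}
Fix a chart and families of kernels $\cK_1,\dots,\cK_h$, with $h$ constant. Let $F$ be a stationary family of perfect complexes on $X_i$. Assume that $F|_U$ is a summand of an iterated extension of the $\Phi(\cK_j,0)|_U$. Then for every constant $\lambda\geq1$ there exist
\begin{itemize}
\item constants $a_1,\dots,a_h\geq1$,
\item an iterated extension $P$ of the $\Phi(\cK_j,a_jM)^c$ on $X$, and
\item a morphism $F\to P(-\lambda MD)$ on $X_i$ which is a split monomorphism in $\cQ_i(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. A pole of stationary order is absorbed by replacing $\lambda$ with $\lambda+1$. So, by \ref{Q:stat}, we may assume that there is a triangle
\[
F'\to F\to Q\xrightarrow{\partial}F'[1]
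\]
on $X_i$, where $Q=\Phi(\cK_h,0)$ and the lemma holds for $F'$.

By Lemma~\ref{lem:theta}, for $Q'=\Phi(\cK_h,a_hM)^c$ with $a_h$ large, there are a constant $\lambda_1\geq\lambda$ and morphisms
\[
\theta\colon Q\to Q'(-\lambda MD),\qquad\theta'\colon Q'\to Q(\lambda_1MD),\qquad\theta'\theta=s^{(\lambda_1-\lambda)M}.
\]
Induction gives $\alpha'\colon F'\to P'(-(\lambda_1+1)MD)$, with a retraction $q'$ in $\cQ_i(M)$. The morphism $\alpha'\partial\theta'\colon Q'\to P'[1](-MD)$ descends to $\delta\colon Q'\to P'[1]$ on $X$. Let $P$ be the fiber of $\delta$.

Since $\delta\theta=s^{(\lambda_1+1-\lambda)M}\alpha'\partial$, the pair $(s^{(\lambda_1+1-\lambda)M}\alpha',\theta)$ extends to a morphism of triangles. Call its middle term $\alpha\colon F\to P(-\lambda MD)$. In $\cQ_i(M)$ we have $q'\delta=\partial\theta'$, so $(q',\theta')$ extends to a morphism of triangles with middle term $q\colon P\to F$. The composite morphism of triangles is the identity on $F'$ and on $Q$. Hence $q\alpha$ is invertible.
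\end{proof}

We come to the main construction.

\begin{proposition}\label{prop:kernel}
There is an integer $\ell$ with the following property. For every $\varepsilon>0$, there are a kernel $\cK$ of Tor-amplitude in $[-\ell,0]$, and integers $j,T,\rho$ with $1\leq\rho\leq\varepsilon T$, such that $Q=\Phi(\cK,0)$ satisfies the following.
\begin{enumerate}
\item The sheaf $\mathcal{H}^0(Q)$ has support $X$, and some morphism from a finite free $\cO_X$-module to $Q$ is surjective on $\mathcal{H}^0$.
\item For every closed point $x$ and every $a\geq2$, we have $\dim H^{-a}(Q\otimes k(x))\leq\rho$.
\item There is a morphism $\psi\colon Q^\vee[1]\to p_*\cO_\Gamma(j)^T$ such that, for every closed point $x$, the cokernel of $H^0(\psi\otimes k(x))$ has dimension at most $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ bound the lengths of the fibers of $\Gamma\to X$. Fix $r\geq2$ with $r\geq n+\dim(I/\fm_yI)$ for all closed points $y\in\Gamma$.

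\smallskip
\textit{Step 1: Jets.} We recall a standard fact on finite determinacy (cf.\ \cite{Tou72}). Let $(\Lambda,\fm)$ be the local ring of $\mathbb{A}^d$ at the origin. Let $\Sigma_e\subseteq(\Lambda/\fm^{e+1})^d$ be the closed set of tuples $h$ with $\dim\Lambda/(h,\fm^{e+1})>e$. If $h\notin\Sigma_e$, then Nakayama's lemma shows that any lift of $h$ to $\Lambda^d$ generates an ideal of colength at most $e$. In particular, the lift is a regular sequence if its entries lie in $\fm$.

It follows that $\Sigma_{e'}$ maps into $\Sigma_e$ for $e'\geq e$. If $e'>(e+1)^d$, then $\Sigma_{e'}$ contains no fiber of the truncation map. Indeed, lift $h$ to polynomials of degree at most $e$ and add $(x_1^{e+1},\dots,x_d^{e+1})$; the result has colength at most $(e+1)^d$. Thus $\operatorname{codim}\Sigma_e\to\infty$. Fix $e$ with $\operatorname{codim}\Sigma_e>n+d\mu$. The integers $\mu,r,e$ do not depend on $\varepsilon$.

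\smallskip
\textit{Step 2: A graded complex.} By \eqref{eq:pure}, there is a pure resolution $\FF$ over $k[z_1,\dots,z_r]$, with $d_0=0$, for which
\[
T:=\beta_1,\qquad\rho:=\mu e(\beta_2+\cdots+\beta_r)
\]
satisfy $\rho\leq\varepsilon T$. Put $S=k[z_1,\dots,z_r,w_1,\dots,w_d]$ and $\FF'=\Kos(w)\otimes_k\FF$. This is the minimal resolution of a graded $S$-module of finite length.

Locally on $\Gamma$, any $r+d$ generators of $I/I^2$ make $\operatorname{gr}_I\cO_W$ into a graded $S$-algebra. We claim that there is an $m$ such that $\FF'\otimes_S\operatorname{gr}_I\cO_W$ is exact in internal degrees $\geq m$, for every such choice. By filtering the module, it suffices to treat the Koszul complex on the generators. Over a local ring, two generating sequences of the same length differ by an invertible matrix. So the stalks of the Koszul homology do not depend on the choice. This homology is finite over $\operatorname{gr}_I\cO_W$ and killed by its positive part, so it lies in bounded degrees. As $\Gamma$ is quasi-compact, the claim follows. We take $m$ larger than $e$ and than the degrees of all generators of $\FF'$.

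\smallskip
\textit{Step 3: General sections.} For $t\gg0$, the global sections of $(I/I^m)(t)$ surject onto its quotient by $\fm_y^{e+1}$ at every closed point $y\in\Gamma$. Choose general sections $g_1,\dots,g_r,h_1,\dots,h_d$.

Failure of the $g$'s to generate $I/I^2$ at a given point has codimension greater than $n$. So they generate it everywhere. Next, identify $\Lambda$ with the local ring at $y$ of the fiber of $p$. The jets of $h$ at $y$ fill a linear subspace of $(\Lambda/\fm^{e+1})^d$ of codimension at most $d\mu$. In this subspace $\Sigma_e$ has codimension greater than $n$. So a general $h$ avoids $\Sigma_e$ at every $y$.

\smallskip
\textit{Step 4: The kernel.} In $\FF'$, replace each summand $S(-a)$ by $(\cO_W/I^{m-a})(-at)$, and substitute $(g,h)$ for $(z,w)$. An entry $S(-a)\to S(-a')$ of the differential becomes a section of $(I^{a-a'}/I^m)((a-a')t)$. So we obtain a well-defined complex $\cK$ of coherent sheaves supported on $\Gamma$.

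We show that $\cK$ is perfect, following Serre's computation of multiplicities by Koszul complexes \cite[Chapter IV]{Ser00}. Near $y\in\Gamma$, trivialize $\cO(t)$ and lift $g,h$ to sections of $I$. For $b\geq m$, let $K_b\subseteq\FF'\otimes_S\cO_W$ be the subcomplex which has $I^{b-a}$ in place of $S(-a)$. Then
\[
\cK=(\FF'\otimes_S\cO_W)/K_m,\qquad K_b=I^{b-m}K_m .
\]
Each $K_b/K_{b+1}$ is exact by Step 2. So the cohomology of $K_b$ surjects onto that of $K_m$ for all $b$. By the Artin--Rees lemma and Nakayama's lemma, $K_m$ is exact near $y$. Hence, near $y$,
\begin{equation}\label{eq:local}
\cK\simeq\Kos(h)\otimes\FF(g),
\end{equation}
where $\FF(g)$ is the pullback of $\FF$ along $z\mapsto g$. Thus $\cK$ is a kernel of Tor-amplitude in $[-\ell,0]$, with $\ell=r+d$.

\smallskip
\textit{Step 5: The estimates.} By \eqref{eq:local} and Step 3,
\[
Q\otimes k(x)\simeq\bigoplus_{y\in\Gamma_x}\FF(g)\otimes\Lambda/(h),\qquad\dim\Lambda/(h)\leq e .
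\]
There are at most $\mu$ summands. This proves (2), and shows that $H^0(Q\otimes k(x))\neq0$.

By \eqref{eq:local}, the natural map from the derived restriction of $\cK$ to $\Gamma$ to its termwise restriction is an isomorphism. The latter has zero differential. So the restriction of $\cK^\dagger$ to $\Gamma$ has a summand $\cO_\Gamma(j)^T[-1]$, dual to $\Kos_d\otimes\FF_1$. Projecting onto it and pushing forward defines $\psi$. On the fiber over $x$, near $y$, the complex $\cK^\dagger$ is $\FF(g)^\vee\otimes\Lambda/(h)$. There $\psi$ is induced by the surjection from its term of degree one onto $(\Lambda/I\Lambda)^T$. The cycles have codimension at most $e\beta_2$ in that term, which proves (3).

Twisting $\cK$ by $\cO(b)$ only changes $j$. It remains to see that the second half of (1) holds for $b\gg0$. Let $H=\mathcal{H}^0(\cK)$, a sheaf on the thickening $\Gamma_m=V(I^m)$. By Serre vanishing, sections of $H(b)$ lift to $\cK(b)$. On $X\times\Gamma_m$, the pullback of $H$ surjects onto the pushforward of $H$ along the graph. Relative Serre vanishing over $X$ then shows that $p_*H(b)$ is globally generated.
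\end{proof}

\begin{convention}
For each $\nu$, apply Proposition~\ref{prop:kernel} with $\varepsilon=\nu^{-d-1}$. This gives a family of kernels $\cK_\circ$ and stationary integers $T,\rho$ with
\begin{equation}\label{eq:small}
\nu^{d+1}\rho\leq T .
\end{equation}
Let $\cK_*$ be the kernel for $\nu=1$, viewed as a constant family. Put $Q_\circ=\Phi(\cK_\circ,0)$ and $Q_*=\Phi(\cK_*,0)$.
\end{convention}

These complexes need not have free summands, even locally. We create some by taking extensions.

\begin{lemma}\label{lem:free}
Let $U$ be a chart.
\begin{enumerate}
\item $\cO_U$ is a summand of an iterated extension of complexes $Q_*[j]|_U$ with $j\geq0$.
\item $\cO_U^T[1]$ is a summand of an iterated extension of $O(1)$ complexes. Each of them is either $Q_\circ|_U$, or $Q_*^r[j]|_U$ with $r=O(\rho)$ and $0\leq j=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \S\ref{ss:aisle}. For (2), write $U=\operatorname{Spec}R$ and $\Gamma\cap p^{-1}(U)=\operatorname{Spec}R'$. Let $L$ be the invertible $R'$-module given by the sheaf $\cO_\Gamma(j)$ of Proposition~\ref{prop:kernel}.

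By \S\ref{ss:Forster}, $Q_\circ^\vee|_U$ is represented by a complex $C$ of finite projective modules in degrees $[0,\ell]$, with $C^a$ free of rank $O(\rho)$ for $a\geq2$. The morphism $\psi$ is represented by a map $C^1/dC^0\to L^T$. Its cokernel has fibers of dimension at most $\rho$, so it has $r=O(\rho)$ generators. Hence the two-term complex
\[
Z=[\,C^0\xrightarrow{(d,0)}C^1\oplus R^r\,]
\]
admits a surjection $H^1(Z)\to L^T$. By construction, $Z^\vee$ is an iterated extension of $Q_\circ|_U$ and $O(1)$ free modules of rank $O(\rho)$ placed in degrees $[-\ell,-1]$.

The $R$-module $R'$ has full support, so it has a nonzero map to every nonzero finite $R$-module. Thus $R$ has a finite filtration whose graded pieces are quotients of $R'$. Also $R'$ is a quotient of $L^{\oplus(n+1)}$, because $L^{-1}$ has $n+1$ generators over $R'$. Therefore $R^T$ has a filtration of constant length whose graded pieces are quotients of $H^1(Z^{\oplus(n+1)})$.

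Now let $0\to V'\to V\to V''\to0$ be exact. Let $Z',Z''$ be complexes of projectives in degrees $0$ and $1$, whose first cohomology modules surject onto $V'$ and $V''$. Lift $Z''^1\to V''$ to $V$. The resulting map $Z''^0\to V$ lands in $V'$, so it lifts to $Z'^1$. The negative of this lift defines an extension of $Z''$ by $Z'$ whose first cohomology surjects onto $V$.

By induction, some iterated extension of $O(1)$ copies of $Z$ has first cohomology surjecting onto $R^T$. It therefore has $R^T[-1]$ as a summand. Dualize, and apply (1) to the free modules which occur in $Z^\vee$.
\end{proof}

\section{Resolution}

The following definition records what is preserved as we shorten a complex.

\begin{definition}
Let $A\geq0$. A \textbf{marked family of height $A$} consists of a stationary integer $T$, a family $P$ of perfect complexes on $X$, and, for each chart,
\begin{itemize}
\item a family of perfect complexes $R_i$ with a morphism $\kappa_i\colon R_i\to P$ on $X$,
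\item a morphism $\iota_i\colon\cO^T\to R_i(-ME_i)$ on $X_i$, and
\item a morphism $q_i\colon P\to\cO^T$ in $\cQ_i(M)$.
\end{itemize}
These are subject to three conditions.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $P$ has type $(A,\rho')$ at scale $N$, for some $\rho'$ with $T/\rho'\to\infty$ as $\nu\to\infty$.
\item\label{M2} $P^\vee$ has type $0$ at scale $M$.
\item\label{M3} In $\cQ_i(M)$ we have $q_i\kappa_i\iota_i=\mathrm{id}$, and $q_i\kappa_j=0$ for $j\neq i$.
\end{enumerate}
\end{definition}

The sections $\iota_i$ vanish to order $M=\nu N$ along the boundary, whereas \ref{M1} holds at the much smaller scale $N$. The next lemma passes between the two scales. Its cost is a factor $\nu^d$ in ranks, which is paid for by \eqref{eq:small}.

\begin{lemma}\label{lem:scale}
Let $\cK$ be a family of kernels and let $a\geq1$ be constant.
\begin{enumerate}
\item If $\cK$ is constant, then $\Phi(\cK,aM)$ has type $(A,\nu^d)$ at scale $N$ for some $A$.
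\item Suppose that $\cK\in D^{\leq0}$, and that some morphism $\cO^{r_0}\to\Phi(\cK,0)$ is surjective on $\mathcal{H}^0$. Then there is a morphism $\cO^r\to\Phi(\cK,aM)$ on $X$ whose cone has type $-1$ at scale $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear resolution of a power of the irrelevant ideal gives an exact sequence
\[
0\to\cO(-d)^{c_d}\to\cdots\to\cO(-1)^{c_1}\to\cO^{c_0}\to\cO(a\nu)\to0
\]
on $\PP^d$, where $c_j=\binom{a\nu+d}{d-j}\binom{a\nu+j-1}{j}=O(\nu^d)$. Pull it back along the map which raises the coordinates to the $N$th power. Then tensor with $\cK$ and apply $\mathbf{R}p_*$. We obtain a morphism
\[
\Phi(\cK,0)^{c_0}\to\Phi(\cK,aM)
\]
whose cone is an iterated extension of the $\Phi(\cK,-jN)^{c_j}[j]$ for $1\leq j\leq d$. By Lemma~\ref{lem:theta}(1), $\Phi(\cK,-jN)$ is a summand of $\Phi(\cK,0)^c$ in every $\cQ_i(N)$. So (1) follows from Lemma~\ref{lem:type}(1).

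In case (2), the same reasoning shows that this cone has type $-1$. So does the cone of $\cO^{r_0}\to\Phi(\cK,0)$, by Lemma~\ref{lem:type}(1). Take the composite $\cO^{r_0c_0}\to\Phi(\cK,aM)$.
\end{proof}

\begin{proposition}\label{prop:start}
There exists a marked family of some height.
\end{proposition}

\begin{proof}
Let $T,\rho$ be as in \eqref{eq:small}, and fix a chart. We construct a family $R$ on $X$ and a morphism $\iota\colon\cO^T\to R(-ME)$ such that
\begin{itemize}
\item $R$ has type $(A',\nu^d\rho)$ at scale $N$ for some $A'$,
\item $R^\vee$ has type $0$ at scale $M$, and
\item $\iota$ is a split monomorphism in $\cQ_i(M)$.
\end{itemize}
The direct sum $P=\bigoplus_iR_i$ over all charts is then marked.

\smallskip
\textit{Step 1: Positive sections.} Apply Lemma~\ref{lem:global} to Lemma~\ref{lem:free}(2). We get a family $P_0$ on $X$ and a morphism $\cO^T\to P_0[-1](-ME)$ which is a split monomorphism in $\cQ_i(M)$. Here $P_0$ is an iterated extension of a constant number of complexes $\Phi(\cK,aM)$ with $a\geq1$. For each $\nu$, each $\cK$ is either $\cK_\circ^c$, or $\cK_*^r[j]$ with $r=O(\rho)$ and $0\leq j=O(1)$.

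By Lemma~\ref{lem:theta}(1), $\Phi(\cK,aM)$ is a summand of $\Phi(\cK,0)^c$ at scale $M$ on every chart. So Proposition~\ref{prop:kernel}(2) and Lemma~\ref{lem:type}(1) show that $P_0^\vee[1]$ has type $(A,\rho)$ at scale $M$, for some $A\geq0$.

\smallskip
\textit{Step 2: Removing the large term in degree one.} Lemma~\ref{lem:scale}(2) applies to each piece $\Phi(\cK,aM)$ of $P_0$. By Serre vanishing, these pieces eventually have $H^1(X,-)=0$. So sections lift through the extensions. By \ref{C:horse}, there is a morphism $\cO^r\to P_0$ on $X$ whose cone has type $-1$ at scale $N$. Form the triangle
\[
P_0[-1]\to P_1\to\cO^r\to P_0 .
\]
Then $P_1$ has type $0$ at scale $N$, and $P_1^\vee$ has type $(A,\rho)$ at scale $M$. Let $\iota\colon\cO^T\to P_1(-ME)$ be the induced morphism. It is a split monomorphism in $\cQ_i(M)$, because a retraction $P_0[-1]\to\cO^T$ extends to $P_1$ by \ref{Q:van}.

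\smallskip
\textit{Step 3: Removing the terms in negative degrees.} Suppose $A\geq1$. Let $\lambda$ be the constant which Proposition~\ref{prop:cancel} attaches to $P_1^\vee$ at scale $M$.

By the dual of Lemma~\ref{lem:free}(1), on each chart $U_j$ the sheaf $\cO$ is a summand of an iterated extension of complexes $\Phi(\cK_*^\dagger[-b],0)=Q_*^\vee[-b]$ with $b\geq0$. Apply Lemma~\ref{lem:global} on every chart and take the direct sum. This gives a family $B$ on $X$, with morphisms $\cO\to B(-\lambda MD_j)$ which are split monomorphisms in $\cQ_j(M)$. The family $B$ is an iterated extension of a constant number of complexes $\Phi(\cK_*^\dagger[-b],aM)$, where $a\geq1$ and $b\geq0$ are constant. Hence $B^\vee[-A]$ has type $(A,1)$ at scale $M$, by Lemmas~\ref{lem:theta}(1) and~\ref{lem:type}(1). Also $B$ has type $(A',\nu^d)$ at scale $N$ for some $A'$, by Lemma~\ref{lem:scale}(1).

Apply Proposition~\ref{prop:cancel} with $G=B^\vee$ and $g=0$. Let $P_2$ be the fiber of
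\[
f^\vee\colon P_1\to B^r[A],\qquad r=O(\rho).
\]
Then $P_2^\vee=\cone(f)$ has type $(A-1,\rho)$ at scale $M$. Part (2) of that proposition gives $\iota^\vee f=0$ on $X_i$. So $\iota$ lifts to $P_2(-ME)$, and the lift is again a split monomorphism in $\cQ_i(M)$. Finally, $P_2$ is an extension of $P_1$ and $B^r[A-1]$, so it has type $(A',\nu^d\rho)$ at scale $N$ for some $A'$. After performing this step $A$ times, we arrive at the required family $R$.
\end{proof}

\begin{proposition}\label{prop:step}
If there is a marked family of height $A\geq1$, then there is one of height $A-1$.
\end{proposition}

\begin{proof}
Let $P$ be marked of height $A$, with $\rho'$ as in \ref{M1}. Let $\lambda$ be the constant which Proposition~\ref{prop:cancel} attaches to $P$ at scale $N$.

\smallskip
\textit{Step 1: Cancelling the top.} Conditions \ref{M1}--\ref{M3} are witnessed by finitely many families of objects, morphisms and identities. Fix $\nu_1$ so large that all of these are valid for $\nu=\nu_1$ and $N\gg0$, and that $T(\nu_1)\geq1$. Choose a constant $\lambda'\geq1$ with $\lambda'E_i\geq\lambda D_i$ for all $i$. Define a new family by
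\[
B_{\nu,N}=P_{\nu_1,\lambda'N}.
\]
Under this substitution, stationary integers become constants and both scales become $O(N)$. So $B$ and $B^\vee[-A]$ have type $(A,1)$ at scale $N$. The first coordinate of $\kappa_i\iota_i$ gives a morphism $\cO\to B(-\lambda ND_i)$ which is a split monomorphism in $\cQ_i(N)$. Thus Proposition~\ref{prop:cancel} applies with $G=B^\vee$. It yields
\[
f\colon G^r[-A]\to P,\qquad r=O(\rho').
\]

\smallskip
\textit{Step 2: Absorbing the bottom.} Apply Lemma~\ref{lem:type}(2) to $B$ in $\cQ_i(N)$. This gives $\eta_i\colon\cO^t[-A]\to B$, where $t$ may be taken constant and independent of $i$. Dualize, shift, and take $r$ copies. We obtain morphisms
\[
v_i\colon G^r[-A]\to\cO^{tr}(mD_i),\qquad m_0\leq m=O(N),
\]
such that $\cone(v_i)^\vee\cong\cone(\eta_i)^r[A-1]$ lies in $\cW(0,1)$.

For large $\nu$ we have
\[
tr\leq T/2\qquad\text{and}\qquad mD_i-ME_i\leq-E_i .
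\]
The first inequality holds by \ref{M1}, and the second because $m=O(N)$ while $M=\nu N$. So we can compose $v_i$ with the last $tr$ coordinates of $\iota_i$, and the composite descends to a morphism $g_i\colon G^r[-A]\to R_i$ on $X$. Put
\[
g=\textstyle\sum_i\kappa_ig_i,\qquad P'=\cone(f+g),\qquad T'=\lfloor T/2\rfloor .
\]

\smallskip
\textit{Step 3: Verification.} As $A>0$, Lemma~\ref{lem:orth}(1) shows that $g$ kills all morphisms from the objects $\cO^{t'}[-A]$, on every chart. By Proposition~\ref{prop:cancel}(1), $P'$ has type $(A-1,\rho')$ at scale $N$. This is \ref{M1}.

Now work in $\cQ_i(M)$. Proposition~\ref{prop:cancel}(2) gives $q_if=0$. Together with \ref{M3}, this yields
\[
q_i(f+g)=(0,v_i)\colon G^r[-A]\to\cO^{T-tr}\oplus\cO^{tr}.
\]
So the first $T'$ coordinates of $q_i$ extend to a morphism $q_i'\colon P'\to\cO^{T'}$. Compose each $\kappa_i$ with $P\to P'$, and restrict each $\iota_i$ to its first $T'$ coordinates. Then \ref{M3} holds for $P'$.

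Let $q_i''\colon P\to\cO^{tr}$ consist of the last $tr$ coordinates of $q_i$. Apply the octahedral axiom to $q_i''(f+g)=v_i$ and dualize. We find that $P'^\vee$ is an extension of $\cone(v_i)^\vee$ and $\cone(\cO^{tr}\to P^\vee)$. The first lies in $\cW(0,1)$ by Step 2, and the second by \ref{M2} for $P$. This proves \ref{M2} for $P'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that we are in the setting of Convention~\ref{conv}. By Propositions~\ref{prop:start} and~\ref{prop:step}, there is a marked family $P$ of height $0$. Eventually, both $P$ and $P^\vee$ lie in $D^{\leq0}$ on every chart. So $P$ is eventually a vector bundle.

The first coordinate of $\kappa_i\iota_i$ is a section of $P\otimes\cA_i(-ME_i)=P\otimes\fa_i^M$. By \ref{M3} it vanishes nowhere on $U_i$. It therefore defines a morphism $P^\vee\to\fa_i^M$ which is surjective over $U_i$.

Let $F$ be a coherent sheaf on $X$, and choose finitely many generators of $F$ on each $U_i$. Fix a large $\nu$. For $N\gg0$, all these generators extend to morphisms $\fa_i^M\to F$. The composites $P^\vee\to\fa_i^M\to F$ are jointly surjective. So $X$ has the resolution property.

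Next, let $X$ be as in the theorem, with $k$ still algebraically closed. It is separated, because $Y$ is. By Nagata's theorem, $X$ is a dense open subscheme of a proper scheme $\overline X$. By \S\ref{ss:RG}, after an admissible blowup of a projective closure of $Y$, the morphism $Y\to X$ extends to $\overline Y\to\overline X$ with $\overline Y$ projective. The preimage of $X$ is $Y$, since $Y$ is dense in $\overline Y$ and proper over $X$. By \S\ref{ss:RG} again, there is an $X$-admissible blowup $X'\to\overline X$ over which the strict transform $Y'$ of $\overline Y$ is finite. The scheme $Y'$ is a blowup of $\overline Y$, so it is projective. It surjects onto $X'$ because $X$ is dense in $X'$. Thus $X'$ has the resolution property, and so does its open subscheme $X$.

Finally, let $k$ be arbitrary and let $F$ be coherent on $X$. Over $\overline k$ there is a surjection from a vector bundle onto the pullback of $F$. It is defined over a finite extension $k'/k$. Its pushforward to $X$ is a surjection from a vector bundle onto $F\otimes_kk'$, and hence onto $F$.
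\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AF}]
The hypothesis implies that $X$ is separated, and it is inherited by every scheme which is affine over $X$. So it holds for the components of the normalization of $X_{\overline k}$. A normal variety with this property is quasi-projective \cite[Corollary 2]{Ben13}. Hence Theorem~\ref{thm:main} applies to $X_{\overline k}$, and we descend to $k$ as above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gen}]
Since $X$ is Noetherian, $D_{\mathrm{qc}}(X)$ is the derived category of quasi-coherent sheaves. An object of $D^{\leq0}_{\mathrm{qc}}(X)$ is therefore represented by a complex of direct sums of vector bundles in degrees $\leq0$. It is the homotopy colimit of its brutal truncations, which proves (1).

A perfect complex has a bounded above resolution by vector bundles, and its sufficiently high syzygies are locally free. This proves (2). Part (3) is equivalent to the resolution property by the theorem of Totaro and Gross \cite[Theorem 1.1]{Tot04}, \cite[Theorem 1.1]{Gro17}.

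For (4), let $f\colon X\to\mathcal{X}$ be the cover and let $F$ be coherent on $\mathcal{X}$. Choose a surjection $V\to f^!F$ from a vector bundle. Then $f_*V$ is a vector bundle, and $f_*V\to f_*f^!F\to F$ is surjective.
\end{proof}

\begin{thebibliography}{HLP25}

\bibitem[AJS10]{AJS10} L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez, and M.~Saor\'in. Compactly generated $t$-structures on the derived category of a Noetherian ring. \textit{J. Algebra} 324, 2010.

\bibitem[Ara04]{Ara04} D.~Arapura. Frobenius amplitude and strong vanishing theorems for vector bundles. \textit{Duke Math. J.} 121, 2004.

\bibitem[Ben13]{Ben13} O.~Benoist. Quasi-projectivity of normal varieties. \textit{Int. Math. Res. Not.}, 2013. arXiv:1112.0975.

\bibitem[Bon10]{Bon10} M.~V.~Bondarko. Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general). \textit{J. K-Theory} 6, 2010.

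\bibitem[dJ]{dJ} A.~J.~de Jong. A result of Gabber. Preprint.

\bibitem[ES09]{ES09} D.~Eisenbud and F.-O.~Schreyer. Betti numbers of graded modules and cohomology of vector bundles. \textit{J. Amer. Math. Soc.} 22, 2009.

\bibitem[Fer03]{Fer03} D.~Ferrand. Conducteur, descente et pincement. \textit{Bull. Soc. Math. France} 131, 2003.

\bibitem[For64]{For64} O.~Forster. \"Uber die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring. \textit{Math. Z.} 84, 1964.

\bibitem[Fuj83]{Fuj83} T.~Fujita. Vanishing theorems for semipositive line bundles. In \textit{Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016. Springer, 1983.

\bibitem[Goo69]{Goo69} J.~E.~Goodman. Affine open subsets of algebraic varieties and ample divisors. \textit{Ann. of Math.} 89, 1969.

\bibitem[Gro12]{Gro12} P.~Gross. The resolution property of algebraic surfaces. \textit{Compos. Math.} 148, 2012.

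\bibitem[Gro17]{Gro17} P.~Gross. Tensor generators on schemes and stacks. \textit{Algebr. Geom.} 4, 2017.

\bibitem[HK84]{HK84} J.~Herzog and M.~K\"uhl. On the Betti numbers of finite pure and linear resolutions. \textit{Comm. Algebra} 12, 1984.

\bibitem[HLP25]{HLP25} M.~Hrbek, P.~Lank, and S.~Pizzirani. Perfectly generated $t$-structures for algebraic stacks. arXiv preprint, 2025.

\bibitem[MS23]{MS23} S.~Mathur and S.~Schr\"oer. The resolution property holds away from codimension three. \textit{Trans. Amer. Math. Soc.} 376, 2023. arXiv:2109.09623.

\bibitem[PS17]{PS17} M.~Perling and S.~Schr\"oer. Vector bundles on proper toric 3-folds and certain other schemes. \textit{Trans. Amer. Math. Soc.} 369, 2017.

\bibitem[RG71]{RG71} M.~Raynaud and L.~Gruson. Crit\`eres de platitude et de projectivit\'e. \textit{Invent. Math.} 13, 1971.

\bibitem[Ser00]{Ser00} J.-P.~Serre. \textit{Local algebra}. Springer, 2000.

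\bibitem[\v{S}P16]{SP16} J.~\v{S}\v{t}ov\'i\v{c}ek and D.~Posp\'i\v{s}il. On compactly generated torsion pairs and the classification of co-$t$-structures for commutative noetherian rings. \textit{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem[SV04]{SV04} S.~Schr\"oer and G.~Vezzosi. Existence of vector bundles and global resolutions for singular surfaces. \textit{Compos. Math.} 140, 2004.

\bibitem[Tot04]{Tot04} B.~Totaro. The resolution property for schemes and stacks. \textit{J. Reine Angew. Math.} 577, 2004.

\bibitem[Tou72]{Tou72} J.-C.~Tougeron. \textit{Id\'eaux de fonctions diff\'erentiables}. Springer, 1972.

\bibitem[TT90]{TT90} R.~W.~Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \textit{The Grothendieck Festschrift, Vol.~III}. Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
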